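# The Hardy space has no localized wavelet basis: a solution of Seip's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seip asked whether a Schwartz function can generate a wavelet Riesz basis of the Hardy space $H^2(\mathbb R)$. We show that it cannot. In fact, every wavelet Riesz basis of $H^2$, with finitely many generators and arbitrary translation and dilation parameters, has a generator satisfying $\int|x|\,|\psi(x)|^2dx=\infty$. For $1<p<\infty$, generators that are $O(|x|^{-\sigma})$ with $\sigma>1+1/p$ cannot even produce a complete uniformly minimal system in $H^p$. Both exponents are optimal. We also exclude localized unconditional wavelet bases of $H^p$ for all $0<p<\infty$.

## 1. Introduction

Write $\hat f(\xi)=\int f(x)e^{-2\pi ix\xi}dx$. For $0<p<\infty$, let $H^p$ be the holomorphic Hardy space of the upper half-plane, regarded through boundary values as a closed subspace of $L^p(\mathbb R)$; see [G]. In particular,
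$$H^2=\{f\in L^2(\mathbb R):\hat f=0\text{ a.e. on }(-\infty,0)\}.$$

### The problem and previous results

Meyer constructed a Schwartz function $\psi$ for which the dyadic system $\{2^{j/2}\psi(2^jx-k)\}_{j,k\in\mathbb Z}$ is an orthonormal basis of $L^2(\mathbb R)$. He asked whether the same is possible in $H^2$.

Auscher [A] proved that it is not: no orthonormal dyadic wavelet for $H^2$ has $|\hat\psi|$ continuous and $O(\xi^{-1/2-\varepsilon})$ at infinity. He also excluded regular *biorthogonal* wavelets, that is, Riesz wavelets whose dual basis is again a wavelet system.

The dual of a wavelet Riesz basis need not be a wavelet system, and then Auscher's dimension-function method does not apply. The remaining question was posed by Seip. It is listed as open by Bownik and Rzeszotnik [BR, Problem 2.2].

> **Seip's problem.** Is there a Schwartz function whose dyadic wavelet system is a Riesz basis of $H^2$?

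For arbitrary translation and dilation parameters, a negative answer is known for the special generators $(x+i)^{-s}$, $s>1$. Their wavelet transforms form weighted Bergman spaces, in which no set is both sampling and interpolating by Seip's density theorems [S]. To my knowledge these are the best previous results.

### New results

Put $\pi(b,a)f(x)=a^{-1/p}f((x-b)/a)$, an isometry of $H^p$. A **wavelet system in $H^p$** is a countable family
$$e_n=\pi(b_n,a_n)\psi_{l(n)},\qquad n\in I,$$
where $b_n\in\mathbb R$ and $a_n>0$ are arbitrary, and $\psi_1,\dots,\psi_L\in H^p$ are finitely many generators, normalized by $\|\psi_l\|_p=1$.

The system is *complete* if its span is dense. It is *uniformly minimal* if there are continuous functionals $e_n^*$ with $e_n^*(e_m)=\delta_{nm}$ and $\sup_n\|e_n^*\|<\infty$. Every normalized Schauder basis, and so every Riesz basis, has both properties. We use the decay condition
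$$|\psi_l(x)|\le C(1+|x|)^{-\sigma},\qquad l=1,\dots,L. \tag{1}$$

**Theorem 1.** *Let $1<p<\infty$, and assume (1) with $\sigma>1+1/p$. Then the wavelet system is not both complete and uniformly minimal in $H^p$. In particular, no ordering makes it a Schauder basis.*

Taking $p=2$ answers Seip's problem in the negative. For Riesz bases much less decay suffices, and we obtain a theorem of Balian–Low type at the critical exponent.

**Theorem 2.** *If a wavelet system is a Riesz basis of $H^2$, then for at least one $l$,*
$$\int_{\mathbb R}|x|\,|\psi_l(x)|^2\,dx=\infty .$$

**Theorem 3.** *Let $0<p<\infty$, and assume (1) with $\sigma>\max(1,1/p)$. Then the wavelet system is not an unconditional basis of $H^p$.*

For regular grids we also obtain a Riesz-basis counterpart of Auscher's theorem, with hypotheses on $\hat\psi$ only.

**Corollary 4.** *Let $\psi\in H^2$ have continuous Fourier transform, with $|\hat\psi(\xi)|\le C\min(\xi^{\varepsilon},\xi^{-1/2-\varepsilon})$ for $\xi>0$ and some $\varepsilon>0$. Then $\{\alpha^{j/2}\psi(\alpha^jx-\beta k)\}_{j,k\in\mathbb Z}$ is not a Riesz basis of $H^2$ for any $\alpha>1$, $\beta>0$.*

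The exponents cannot be lowered.

**Proposition 5.**

*(a) There is an orthonormal dyadic wavelet for $H^2$ satisfying (1) with $\sigma=1$. Hence Theorem 2 fails if $|x|$ is replaced by $|x|^{s}$ with $0\le s<1$, and Theorem 3 fails for $p=2$, $\sigma=1$.*

*(b) If $1<p<\infty$ and $\sigma<1+1/p$, some singly generated dyadic system satisfying (1) is complete and uniformly minimal in $H^p$. For $p=2$ it is a Schauder basis in a suitable order.*

Thus in $H^2$ the critical decay exponent is $1$ for Riesz bases and $3/2$ for Schauder bases. We do not decide the endpoint $\sigma=1+1/p$ of Theorem 1, or the case of conditional bases for $p\le1$.

### Method

Lemma 8 below is a one-scale form of estimates in the treatment of the Frazier–Jawerth $\varphi$-transform [FJ] by Georgiadis, Johnsen and Nielsen [GJN]. They define the synthesis operator through an absolute integrability condition, so that it does not depend on any order of summation, and they estimate it scale by scale [GJN, §§3, 5].

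We sum the *errors* $(u-d_n)e_n$ rather than the wavelets. Here $u$ is a Blaschke factor and $d_n$ is the approximate value of $u$ where $e_n$ is concentrated. In Theorem 1 the errors are absolutely summable against every bounded sequence, so we need to know nothing about the dual system except that it is bounded.

Synthesizing the errors gives a compact operator $K$ such that multiplication by $u$, minus $K$, is diagonal in the system $(e_n)$. This is impossible, because multiplication by $u$ on $H^p$ has Fredholm index $-1$.

The stability of this index is classical. Index obstructions to localized bases are also familiar in the theory of Wannier functions, which suggested their use here. See Ludewig and Thiang [LT], who treat orthonormal bases on manifolds of polynomial growth.

## 2. Three lemmas

Write $\langle x\rangle=(1+x^2)^{1/2}$ and
$$u(x)=\frac{x-i}{x+i},\qquad Sf=uf .$$
Then $S$ is an isometry of $H^p$ onto $\{f\in H^p:f(i)=0\}$. For real $x,b$,
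$$|u(x)-u(b)|=\frac{2|x-b|}{\langle x\rangle\langle b\rangle},\qquad |u(x)-1|=\frac2{\langle x\rangle}. \tag{2}$$
Call an operator on $H^p$ *approximable* if it is an operator-norm limit of bounded finite-rank operators.

**Lemma 6.** *Let $0<p<\infty$, let $(e_n)$ be any complete family in $H^p$, and let $|d_n|=1$. There is no approximable operator $K$ on $H^p$ such that $Ke_n=(u-d_n)e_n$ for all $n$.*

*Proof.* For such a $K$ we have $(S-K)e_n=d_ne_n$, so $S-K$ has dense range. We contradict this by a form of the index argument that also covers $p<1$.

Choose $h\in H^p$ with $h(i)=1$. The map $(f,z)\mapsto Sf+zh$ is an isomorphism of $H^p\oplus\mathbb C$ onto $H^p$. Write $K=E+F$, where
$$Ff=\sum_{q=1}^d\phi_q(f)g_q$$
with continuous functionals $\phi_q$, and where $\|E\|$ is so small that $(f,z)\mapsto(S-E)f+zh$ is still an isomorphism. This is possible by the Neumann series, since $\|\cdot\|_p^{\min(1,p)}$ is subadditive.

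Let $\Phi=\operatorname{span}\{\phi_q\}$. By the last isomorphism, the space
$$\mathcal L=\{\ell\in(H^p)^*:\ell\circ(S-E)\in\Phi\}$$
has dimension $\dim\Phi+1$. The linear map $\ell\mapsto\ell\circ(S-K)$ sends $\mathcal L$ into $\Phi$, so its kernel is nontrivial. Thus a nonzero continuous functional annihilates the range of $S-K$, a contradiction. ∎

Divide a wavelet system into scales by setting
$$I_j=\{n\in I:2^j\le a_n<2^{j+1}\},\qquad j\in\mathbb Z .$$

**Lemma 7.** *For a uniformly minimal wavelet system in $H^p$ there is $N$ such that, for every $j$ and every bounded interval $J$,*
$$\#\{n\in I_j:b_n\in J\}\le N(1+2^{-j}|J|). \tag{3}$$

*Proof.* For $n\ne m$ we have $e_n^*(e_n-e_m)=1$. Hence $\|e_n-e_m\|_p\ge\delta$ for a fixed $\delta>0$. Translation and dilation are continuous in $L^p$, so
$$\mathcal C=\{\pi(b,a)\psi_l:0\le b\le1,\ 1\le a\le2,\ 1\le l\le L\}$$
is compact. Its $\delta$-separated subsets therefore have at most some number $N$ of elements. The $e_n$ with $n\in I_j$ and $b_n\in[s,s+2^j]$ lie in the isometric copy $\pi(s,2^j)\mathcal C$. Now cover $J$ by at most $1+2^{-j}|J|$ such intervals. ∎

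For $n\in I_j$ put
$$w_{n,\tau}(x)=2^{-j/p}(1+2^{-j}|x-b_n|)^{-\tau}.$$
The next lemma is a one-scale form of the synthesis estimates of [FJ] and [GJN, §5.1].

**Lemma 8.** *Assume (3). With constants independent of $j$:*

*(a) if $\tau>1$, then $\sum_{n\in I_j}w_{n,\tau}(x)\le C2^{-j/p}$ for all $x$;*

*(b) if $\tau>\max(1,1/p)$, then $\big\|\sum_{n\in I_j}|c_n|w_{n,\tau}\big\|_p^p\le C\sum_{n\in I_j}|c_n|^p$.*

*Proof.* For each integer $k\ge0$, at most $4N$ indices $n\in I_j$ satisfy $k\le2^{-j}|x-b_n|<k+1$. This gives (a).

For $p\le1$, part (b) follows from the subadditivity of $\|\cdot\|_p^p$ and from $\tau p>1$. For $p>1$, Hölder's inequality and (a) give
$$\Big(\sum_{n\in I_j}|c_n|w_{n,\tau}\Big)^p\le C2^{-j(1-1/p)}\sum_{n\in I_j}|c_n|^pw_{n,\tau}.$$
Integrate, using $\int w_{n,\tau}=C_\tau2^{j(1-1/p)}$. ∎

## 3. Proofs of Theorems 1 and 3

In both proofs we assume the contrary. The system is then complete and uniformly minimal, so (3) holds. Define
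$$d_n=\begin{cases}u(b_n),&a_n<1,\\ 1,&a_n\ge1,\end{cases}\qquad r_n=(u-d_n)e_n\in H^p .$$
By Lemma 6 it suffices to show that
$$Kf=\sum_{n\in I}e_n^*(f)\,r_n \tag{4}$$
defines an approximable operator, because then $Ke_n=r_n$.

Let $0<\theta\le1$. Since $|u(x)-u(b)|\le2$, formula (2) gives
$$|u(x)-u(b)|\le2|x-b|^\theta\langle x\rangle^{-\theta},\qquad |u(x)-1|\le2\langle x\rangle^{-\theta}.$$
By (1), $|e_n|\le Cw_{n,\sigma}$. Consequently
$$|r_n(x)|\le C\min(1,2^{j\theta})\,\langle x\rangle^{-\theta}\,w_{n,\sigma-\theta}(x),\qquad n\in I_j. \tag{5}$$

### Proof of Theorem 1

Since $p>1$ and $\sigma>1+1/p$, we can choose $\theta\in(1/p,1]$ with $\sigma-\theta>1$. By (5) and Lemma 8(a),
$$\sum_{n\in I}|r_n(x)|\le C\langle x\rangle^{-\theta}\Big(\sum_{j<0}2^{j(\theta-1/p)}+\sum_{j\ge0}2^{-j/p}\Big)\le C'\langle x\rangle^{-\theta}.$$
The right side belongs to $L^p$. For every set $I'\subset I$,
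$$\Big\|\sum_{n\in I'}e_n^*(f)r_n\Big\|_p\le\Big(\sup_n\|e_n^*\|\Big)\,\|f\|_p\,\Big\|\sum_{n\in I'}|r_n|\Big\|_p .$$
By dominated convergence, the series (4) converges in operator norm, in any order. Its partial sums are finite-rank operators on $H^p$. Hence $K$ is approximable, contradicting Lemma 6. ∎

### Proof of Theorem 3

Write $c_n=e_n^*(f)$. Unconditionality gives $\|\sum_{n\in F}\varepsilon_nc_ne_n\|_p\le C\|f\|_p$ for all finite sets $F$ and all signs $\varepsilon_n$. We first show that
$$\sum_{n\in I_j}|c_n|^p\le C\|f\|_p^p\quad\text{uniformly in }j. \tag{6}$$

Choose $M$ with $\int_{-M}^M|\psi_l|^p\ge\frac12$ for all $l$. By (3), the intervals $J_n=[b_n-Ma_n,b_n+Ma_n]$, $n\in I_j$, have overlap bounded independently of $j$. For finite $F\subset I_j$, Khintchine's inequality gives
$$\frac12\sum_{F}|c_n|^p\le\int\sum_F\mathbf 1_{J_n}|c_ne_n|^p\le C\int\Big(\sum_F|c_ne_n|^2\Big)^{p/2}\le C\,\mathbb E\Big\|\sum_F\varepsilon_nc_ne_n\Big\|_p^p .$$
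This proves (6).

Choose $\theta\in(0,1]$ with $\sigma-2\theta>\max(1,1/p)$, and let $K_jf=\sum_{n\in I_j}c_nr_n$.

*Each $K_j$ is approximable.* For fixed $j$ we have $\langle b_n\rangle\le C_j\langle x\rangle(1+2^{-j}|x-b_n|)$. Hence (5) yields
$$|r_n|\le C_j\langle b_n\rangle^{-\theta}w_{n,\sigma-2\theta}.$$
By (6) and Lemma 8(b), any collection of terms with $|b_n|>R$ defines an operator of norm at most $C_jR^{-\theta}$. By (3), only finitely many terms have $|b_n|\le R$.

*The norms $\|K_j\|$ decay geometrically.* Put $g=\sum_{n\in I_j}|c_n|w_{n,\sigma-\theta}$. By (6) and Lemma 8,
$$\|g\|_p\le C\|f\|_p,\qquad\|g\|_\infty\le C2^{-j/p}\|f\|_p .$$
For $j<0$, (5) therefore gives $\|K_j\|\le C2^{j\theta}$. For $j\ge0$, use (5) and split the integral at $|x|=2^{j/2}$:
$$\|K_jf\|_p^p\le C\big(2^{j/2}\|g\|_\infty^p+2^{-j\theta p/2}\|g\|_p^p\big)\le C\big(2^{-j/2}+2^{-j\theta p/2}\big)\|f\|_p^p .$$

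Thus $\sum_j\|K_j\|^{\min(1,p)}<\infty$, and $K=\sum_jK_j$ is approximable. This contradicts Lemma 6. ∎

## 4. Proof of Theorem 2

Now $p=2$, and no pointwise bound on the generators is available. We show that the errors are square summable *on average over translations* of the system. We then construct a limit of translates that is still a Riesz basis and has square summable errors.

We need one Littlewood–Paley estimate.

**Lemma 9.** *Let $\psi\in H^2$ satisfy $\int|y||\psi(y)|^2dy<\infty$. Let $\chi\in C_c^\infty(0,\infty)$, and define $\psi^{(j)}$ by $\widehat{\psi^{(j)}}(\xi)=\chi(2^{-j}\xi)\hat\psi(\xi)$. Then*
$$\sum_{j\in\mathbb Z}2^{-j}\|\psi^{(j)}\|_2^2<\infty,\qquad\sum_{j\in\mathbb Z}\int(1+|y|)\,|\psi^{(j)}(y)|^2dy<\infty .$$

*Proof.* Plancherel's theorem gives, for every $g\in L^2$,
$$\iint\frac{|\hat g(\xi)-\hat g(\eta)|^2}{|\xi-\eta|^2}\,d\xi\,d\eta=4\pi^2\int|y||g(y)|^2dy. \tag{7}$$
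Take $g=\psi$ and restrict the integral to $\eta<0<\xi$. This yields
$$\int_0^\infty|\hat\psi(\xi)|^2\,\frac{d\xi}{\xi}<\infty. \tag{8}$$
The first assertion follows because $\sum_j2^{-j}|\chi(2^{-j}\xi)|^2\le C/\xi$.

The $\ell^2(\mathbb Z)$-valued function $X(\xi)=(\chi(2^{-j}\xi))_j$ is bounded on $\mathbb R$. In particular $\sum_j\|\psi^{(j)}\|_2^2<\infty$. Also $\|X'(\xi)\|\le C/\xi$ for $\xi>0$, so
$$\|X(\xi)-X(\eta)\|\le C\min(1,|\xi-\eta|/\xi),\qquad\xi>0,\ \eta\in\mathbb R .$$
It follows that
$$\frac{\|X(\xi)\hat\psi(\xi)-X(\eta)\hat\psi(\eta)\|^2}{|\xi-\eta|^2}\le C\frac{|\hat\psi(\xi)-\hat\psi(\eta)|^2}{|\xi-\eta|^2}+C|\hat\psi(\xi)|^2\min\Big(\frac1{|\xi-\eta|^2},\frac1{\xi^2}\Big).$$
The integral of the last minimum over $\eta$ is $4/|\xi|$. So the right side is integrable on $\mathbb R^2$, by (7) and (8). Applying (7) to each $\psi^{(j)}$ completes the proof. ∎

### Setting

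Suppose that every generator satisfies $\int|y||\psi_l|^2<\infty$, and that $(e_n)$ is a Riesz basis of $H^2$. Then there are $A,B>0$ such that
$$A\sum|c_n|^2\le\Big\|\sum c_ne_n\Big\|_2^2\le B\sum|c_n|^2, \tag{9}$$
$$\sum|\langle f,e_n\rangle|^2\ge A\|f\|_2^2\qquad(f\in H^2). \tag{10}$$
By Lemma 7, (3) holds.

Let $\Omega=\mathbb R\times(0,\infty)\times\{1,\dots,L\}$. For $\omega=(b,a,l)\in\Omega$, put
$$e_\omega=\pi(b,a)\psi_l,\qquad V(\omega)=\|(u-u(b))e_\omega\|_2^2 .$$
Both depend continuously on $\omega$. Every compact subset of $\Omega$ lies in one of the compact sets
$$Q_m=\{(b,a,l):|b|\le m,\ 2^{-m}\le a\le2^m\},\qquad m\ge1 .$$

For $t\in\mathbb R$, let
$$\Gamma_t=\{(b_n-t,a_n,l(n)):n\in I\}.$$
The translated system $(e_\omega)_{\omega\in\Gamma_t}$ satisfies (3), (9) and (10) with the same constants. For a Borel function $G\ge0$ on $\Omega$, define the upper mean
$$\mathfrak M(G)=\limsup_{R\to\infty}\frac1R\int_0^R\sum_{\omega\in\Gamma_t}G(\omega)\,dt .$$
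It is monotone, subadditive and positively homogeneous.

### Step 1: the mean error is bounded

*There is $C_0\in(0,\infty)$ such that $\mathfrak M(V\mathbf 1_{Q_m})\le C_0$ for all $m$.*

By (2),
$$\int_{\mathbb R}|u(b+h)-u(b)|^2db=\frac{8\pi h^2}{4+h^2}.$$
Also $V(b,a,l)=\int|u(b+ay)-u(b)|^2|\psi_l(y)|^2dy$. Hence, for $2^j\le a<2^{j+1}$,
$$\int_{\mathbb R}V(b,a,l)\,db\le v_j:=8\pi\sum_{l'=1}^L\int\min(1,4^jy^2)\,|\psi_{l'}(y)|^2dy .$$
Since $\sum_j2^{-j}\min(1,4^jy^2)\le4|y|$, the moment hypothesis gives $\sum_j2^{-j}v_j<\infty$.

For $0\le t\le R$, an index $n\in I_j$ contributes a point of $\Gamma_t\cap Q_m$ only if $|j|\le m$ and $b_n\in[-m,R+m]$. Therefore (3) gives
$$\mathfrak M(V\mathbf 1_{Q_m})\le\limsup_{R\to\infty}\frac NR\sum_{|j|\le m}\big(1+2^{-j}(R+2m)\big)v_j\le N\sum_{j\in\mathbb Z}2^{-j}v_j=:C_0 .$$

### Step 2: on average, coefficients do not escape to infinity

*Let $\hat f\in C_c^\infty(0,\infty)$ and $G_f(\omega)=|\langle f,e_\omega\rangle|^2$. Then $\mathfrak M(G_f\mathbf 1_{\Omega\setminus Q_m})\to0$ as $m\to\infty$.*

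We first record a counting inequality. Fix $s,y\in\mathbb R$. If $n\in I_j$ and $b_n+a_ny\in[s,s+R]$, then $b_n$ lies in a fixed interval of length $R+2^j|y|$. By (3), there are at most $N(1+|y|+2^{-j}R)$ such $n$. Substituting $s=b_n-t+a_ny$ and using Tonelli's theorem, we get for all measurable $h,\rho\ge0$
$$\frac1R\int_0^R\sum_{n\in I_j}\int h(b_n-t+a_ny)\rho(y)\,dy\,dt\le N\|h\|_1\int\Big(2^{-j}+\frac{1+|y|}R\Big)\rho(y)\,dy. \tag{11}$$

Let $\operatorname{supp}\hat f\subset[\xi_0,\xi_1]$ with $\xi_0>0$. Choose $\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $[\xi_0,2\xi_1]$. In the notation of Lemma 9, put $\rho_j=\sum_l|\psi_l^{(j)}|^2$.

For $2^j\le a<2^{j+1}$, Plancherel's theorem shows that $\langle f,e_\omega\rangle=\langle f,\pi(b,a)\psi_l^{(j)}\rangle$. By Cauchy–Schwarz with the weight $|f|$,
$$G_f(b,a,l)\le\|f\|_1\int|f(b+ay)|\,\rho_j(y)\,dy. \tag{12}$$

Fix $k\ge1$. By (11) and (12), the scales $|j|>k$ contribute at most
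$$N\|f\|_1^2\Big(\sum_{|j|>k}2^{-j}\int\rho_j+\frac1R\sum_{j\in\mathbb Z}\int(1+|y|)\rho_j\Big)$$
to the average over $[0,R]$. By Lemma 9, the second term vanishes as $R\to\infty$, and the first is arbitrarily small when $k$ is large.

Now let $|j|\le k$ and $m>k$. A point $(b,a,l)\notin Q_m$ of scale $j$ has $|b|>m$. So for each $y$, either $|b+ay|>m/2$ or $|y|>2^{-k-2}m$. Split (12) accordingly and apply (11) to each part. The contribution of scale $j$ to $\mathfrak M(G_f\mathbf 1_{\Omega\setminus Q_m})$ is then at most
$$N2^{-j}\|f\|_1\Big(\|\rho_j\|_1\int_{|s|>m/2}|f(s)|\,ds+\|f\|_1\int_{|y|>2^{-k-2}m}\rho_j(y)\,dy\Big).$$
This tends to $0$ as $m\to\infty$. Letting first $m\to\infty$ and then $k\to\infty$ proves the claim.

### Step 3: good translates

Choose a sequence $(f_s)_{s\ge1}$ that is dense in the unit sphere of $H^2$, with $\hat f_s\in C_c^\infty(0,\infty)$. By Step 2, there are $m_s$ such that
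$$\mathfrak M(G_{f_s}\mathbf 1_{\Omega\setminus Q_{m_s}})\le2^{-s-2}A .$$
For $\nu\ge1$, put
$$W_\nu=\frac1{4C_0}V\mathbf 1_{Q_\nu}+\frac2A\sum_{s\le\nu}G_{f_s}\mathbf 1_{\Omega\setminus Q_{m_s}} .$$
By Step 1, $\mathfrak M(W_\nu)\le\frac14+\frac12<1$. So there is a translate $\Lambda_\nu=\Gamma_{t_\nu}$ with $\sum_{\omega\in\Lambda_\nu}W_\nu(\omega)<1$. Together with (10), this gives
$$\sum_{\omega\in\Lambda_\nu\cap Q_\nu}V(\omega)\le4C_0, \tag{13}$$
$$\sum_{\omega\in\Lambda_\nu\cap Q_{m_s}}|\langle f_s,e_\omega\rangle|^2\ge\frac A2\qquad(s\le\nu). \tag{14}$$

### Step 4: passage to the limit

By (3), there are numbers $N_m$ with $\#(\Lambda_\nu\cap Q_m)\le N_m$ for all $\nu$. Enumerate $\Lambda_\nu=(\omega_{\nu,q})_{q\ge1}$ by listing first its points in $Q_1$, then those in $Q_2\setminus Q_1$, and so on. Then $\omega_{\nu,q}\notin Q_m$ whenever $q>N_m$.

By a diagonal argument, pass to a subsequence of the $\nu$ along which, for each $q$, the points $\omega_{\nu,q}$ either converge in $\Omega$ or eventually leave every compact set. Let $I_\infty$ be the set of $q$ for which they converge, and call the limits $\omega_q$. The family $(e_{\omega_q})_{q\in I_\infty}$ has three properties.

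*It satisfies (9).* For finitely supported coefficients, (9) passes to the limit by continuity of $\omega\mapsto e_\omega$.

*It is complete.* Fix $s$. For large $\nu$,
$$\Lambda_\nu\cap Q_{m_s}\subset\{\omega_{\nu,q}:q\in I_\infty,\ q\le N_{m_s}\}.$$
Taking the limit of a finite sum, (14) gives
$$\sum_{q\in I_\infty}|\langle f_s,e_{\omega_q}\rangle|^2\ge A/2 .$$
By the upper bound in (9), the map $f\mapsto(\langle f,e_{\omega_q}\rangle)_q$ is bounded into $\ell^2$. The inequality therefore extends from the $f_s$ to every unit vector of $H^2$.

*It satisfies $\sum_{q\in I_\infty}V(\omega_q)\le4C_0$.* For any finite set of indices $q\in I_\infty$, the points $\omega_{\nu,q}$ lie in $Q_\nu$ when $\nu$ is large. Now use (13) and the continuity of $V$.

By the first two properties, the synthesis operator
$$T:\ell^2(I_\infty)\to H^2,\qquad Tc=\sum_qc_qe_{\omega_q},$$
is an isomorphism. Let $d_q$ be the value of $u$ at the first coordinate of $\omega_q$. By the third property, the operator
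$$T'c=\sum_qc_q(u-d_q)e_{\omega_q}$$
is Hilbert–Schmidt from $\ell^2(I_\infty)$ to $H^2$. Thus $K=T'T^{-1}$ is approximable, and $Ke_{\omega_q}=(u-d_q)e_{\omega_q}$. This contradicts Lemma 6 and proves Theorem 2. ∎

## 5. Proof of Corollary 4

Let $T_\eta c=\sum_{j,k}c_{jk}\,\alpha^{j/2}\eta(\alpha^j\cdot-\beta k)$. Suppose first that $\hat\eta$ is supported in $[2^m,2^{m+1}]$ and that $|\hat\eta|\le M$. Periodization and Cauchy–Schwarz give
$$\begin{aligned}\sum_k|\langle f,\eta(\cdot-\beta k)\rangle|^2&=\frac1\beta\int_0^{1/\beta}\Big|\sum_{q\in\mathbb Z}(\hat f\,\overline{\hat\eta})(\xi+q/\beta)\Big|^2d\xi\\&\le\frac{1+\beta2^m}\beta\,M^2\int_{2^m}^{2^{m+1}}|\hat f|^2 .\end{aligned}$$
The intervals $\alpha^j[2^m,2^{m+1}]$, $j\in\mathbb Z$, have overlap bounded in terms of $\alpha$ alone. Rescaling and summing over $j$ gives $\|T_\eta\|\le C(1+2^{m/2})M$. By the triangle inequality, for every $\eta\in H^2$,
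$$\|T_\eta\|\le C\sum_{m\in\mathbb Z}(1+2^{m/2})\sup_{[2^m,2^{m+1}]}|\hat\eta| . \tag{15}$$

For $\eta=\psi$ this series converges. Cutting $\hat\psi$ off near $0$ and $\infty$ and then mollifying, we find $\varphi$ with $\hat\varphi\in C_c^\infty(0,\infty)$ for which the right side of (15), with $\eta=\psi-\varphi$, is arbitrarily small.

If $T_\psi:\ell^2(\mathbb Z^2)\to H^2$ were invertible, $T_\varphi$ would therefore be invertible for a Schwartz function $\varphi$. This contradicts Theorem 1. ∎

## 6. Proof of Proposition 5

For $-1<\gamma<1$, let
$$g_\gamma(x)=\int_1^2\big((\xi-1)(2-\xi)\big)^\gamma e^{2\pi ix\xi}\,d\xi .$$
By Poisson's integral for Bessel functions,
$$g_\gamma(x)=c_\gamma e^{3\pi ix}|x|^{-\gamma-1/2}J_{\gamma+1/2}(\pi|x|).$$
Since $g_\gamma$ is bounded and $J_\nu(t)=O(t^{-1/2})$ as $t\to\infty$,
$$|g_\gamma(x)|\le C(1+|x|)^{-1-\gamma}. \tag{16}$$

**(a)** We have $\hat g_0=\mathbf 1_{[1,2]}$. The integer translates of $g_0$ form an orthonormal basis of the functions with spectrum in $[1,2]$, and the intervals $[2^j,2^{j+1}]$ tile $(0,\infty)$. Hence $g_0$ is the classical Shannon-type orthonormal wavelet for $H^2$. By (16) it satisfies (1) with $\sigma=1$, and $\int|x|^s|g_0|^2<\infty$ for $0\le s<1$.

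**(b)** Choose $0<\gamma<1/p$ with $1+\gamma\ge\sigma$, and let $p'$ be the conjugate exponent. By (16), $g_\gamma$ belongs to $H^p\cap L^1$ and satisfies (1). Moreover $g_{-\gamma}\in L^{p'}$, because $(1-\gamma)p'>1$. Put
$$e_{jk}=2^{j/p}g_\gamma(2^j\cdot-k),\qquad h_{jk}=2^{j/p'}g_{-\gamma}(2^j\cdot-k).$$
The norms $\|e_{jk}\|_p$ and $\|h_{jk}\|_{p'}$ do not depend on $j,k$.

Since $e_{jk}$ and $\hat h_{j'k'}$ are integrable, Fubini's theorem gives
$$\int e_{jk}\overline{h_{j'k'}}=\int\hat e_{jk}\overline{\hat h_{j'k'}} .$$
For $j\ne j'$ the spectra overlap in a null set, so this vanishes. For $j=j'$ it equals $\int_1^2e^{-2\pi i(k-k')\xi}d\xi=\delta_{kk'}$. Thus the system is uniformly minimal.

To prove completeness, let $\hat f\in C_c^\infty(1,2)$. The quotient $\hat f/\hat g_\gamma$ on $(1,2)$ extends to a smooth $1$-periodic function. Hence $f=\sum_kc_kg_\gamma(\cdot-k)$ with $c\in\ell^1$. By dilation, the closed span of the system contains every $f$ with
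$$\hat f\in C_c^\infty\big((0,\infty)\setminus\{2^j:j\in\mathbb Z\}\big).$$

Suppose $h\in L^{p'}$ satisfies $\int e_{jk}\bar h=0$ for all $j,k$. Then the restriction of $\hat h$ to $(0,\infty)$ is supported on $\{2^j\}$. If $\hat\varphi\in C_c^\infty(0,\infty)$, then $h*\varphi$ has finite spectrum, so it is an exponential polynomial. It also lies in $L^{p'}$ with $p'<\infty$, so it is zero. Thus $h$ annihilates all functions with Fourier transform in $C_c^\infty(0,\infty)$. These are dense in $H^p$, so the system is complete.

Finally, let $p=2$. We use Babenko's mechanism for conditional bases [B]. Since $0<2\gamma<1$, the periodic extension of $w=|\hat g_\gamma|^2$ from $[1,2]$ is an $A_2$ weight. By the Hunt–Muckenhoupt–Wheeden theorem [HMW], the exponentials $e^{-2\pi ik\xi}$, in the order $k=0,1,-1,2,-2,\dots$, form a Schauder basis of $L^2([1,2],w)$.

So for each $j$, the family $(e_{jk})_k$ in this order is a Schauder basis of the functions with spectrum in $[2^j,2^{j+1}]$, with basis constant independent of $j$. Enumerate $\mathbb Z^2$ in any way that preserves this order within each scale. Every partial-sum projection is then an orthogonal direct sum of one-scale partial-sum projections. These projections are therefore uniformly bounded, and the complete system $(e_{jk})$ is a Schauder basis of $H^2$. ∎
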